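# An inequality form of Burke's theorem and cube-root fluctuations for the Seppäläinen–Johansson and corner growth models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Seppäläinen–Johansson model, its two-weight generalization, and the corner growth model, for a class of weight distributions that contains every bounded distribution. We show that Burke's theorem survives as a pair of inequalities in the convex order. From these we determine the order of the mean correction and of the variance of the passage time in terms of the curvature of the limit shape, and we prove that this curvature is a doubling measure. No hypothesis on the limit shape is made. In the non-critical range of directions, the variance is of order exactly $n^{2/3}$ in a dense set of directions and in an averaged sense, and of order at least $n^{2/3}$ in almost every direction.

## 1. Introduction

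Let $\omega_v$, $v\in\mathbb Z^2$, be i.i.d., non-negative and not almost surely constant. We assume throughout that for some $M\ge0$,
$$\mathbb P(\omega>a+b+M)\le \mathbb P(\omega>a)\,\mathbb P(\omega>b)\qquad\text{for all }a,b\ge0.\tag{W}$$
When $M=0$ the law is called *new better than used* (NBU). In general, (W) says that $\omega+M$ is NBU. The condition holds for every bounded law and for every law whose tail is within constant factors of a log-concave tail. Examples of the latter are geometric laws, gamma laws of shape at least one, and their products with an independent Bernoulli variable. Condition (W) implies a finite exponential moment.

For $u\le v$ we consider two passage times, both optimized over up-right paths from $u$ to $v$.

* In the *Seppäläinen–Johansson (SJ) model*, the horizontal edge entering a vertex $z$ costs $\omega_z$, vertical edges are free, and $F(u,v)$ is the least total cost. To treat both models together we put $L=-F$.
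* In the *corner growth (CG) model*, $L(u,v)$ is the largest sum of weights over the vertices of a path, with $u$ excluded.

The limit shape $g(x,y)=\lim_n L(0,(\lfloor nx\rfloor,\lfloor ny\rfloor))/n$ is concave and homogeneous [17, 24]. We write $\gamma(\xi)=g(\xi,1)$ and call $\kappa=-\gamma''$ the *curvature measure*.

In the *generalized SJ model* of Ransford [22], the horizontal and vertical edges entering $z$ cost $B_za_z$ and $(1-B_z)b_z$. Here $B$, $a$, $b$ are independent i.i.d. non-negative families and $B$ is Bernoulli.

The SJ model is exactly solvable for Bernoulli weights, and there it has Tracy–Widom fluctuations of order $n^{1/3}$ [11, 16, 24]. A few related laws are also solvable [4, 18]. The CG model is solvable for exponential and geometric weights [15]. Ransford [22] carried the Bernoulli result over to the generalized model and recorded the conjecture that the exponent and the limit law do not depend on the weights. For the behaviour along the critical line see [23].

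Much less is known for general weights. Universality holds in directions that approach an axis polynomially fast [2, 7]. In a fixed direction, the classical bounds on the variance are of order $\log n$ from below and $n/\log n$ from above [6, 19]. The relation $\chi=2\xi-1$ between the fluctuation and wandering exponents is known conditionally [10]. Power savings were recently obtained for rotationally invariant models [1, 5]. Differentiability and strict convexity of the limit shape for exponential first-passage percolation were announced in [20], and differentiability for the general CG model is proved in [14].

In solvable models, the probabilistic proofs of the exponent $1/3$ rest on Burke's theorem [3, 8, 9], which says that a random walk with exponential steps is a stationary profile. This fails for general weights. We show that it can be replaced by two inequalities.

The proof of these inequalities was suggested by the integration by parts of Gu and Quastel [13] for the KPZ equation, in which translation invariance reduces a covariance to terms supported where two paths meet. To pass from the inequalities to fluctuations, we adapt the coupling method of [3, 9] and Rains' identity [21], as used by Emrah, Janjigian and Seppäläinen [12].

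## 2. Main results

Let $S$ be a two-sided random walk with $S_0=0$ and mean-one exponential increments, independent of the weights. Starting from $h_0=\rho S$, consider four evolutions:
$$\begin{aligned}
&\text{(A1)}\quad h_t(x)=\min\{h_t(x-1)+\omega_{x,t},\ h_{t-1}(x)\}, &&0<\rho<\mathbb E\omega,\\
&\text{(A2)}\quad h_t(x)=\max\{h_t(x-1),\ h_{t-1}(x)\}+\omega_{x,t}, &&\rho>\mathbb E\omega,\\
&\text{(B1)}\quad h_t(x)=\max\nolimits_{z\le x}\{h_{t-1}(z)-\omega_{t,z}\}, &&\rho>0,\\
&\text{(B2)}\quad h_t(x)=\max\{h_{t-1}(x-1),\ h_{t-1}(x)\}+\omega_{t-x,x}, &&\rho>0.
\end{aligned}$$
In each case $h_t(x)$ means the optimum over paths that start from the initial profile. Systems (A1) and (B1) are the SJ model read along rows and along columns. Systems (A2) and (B2) are the CG model read along rows and along antidiagonals. We write $U\le_{cx}V$ if $\mathbb E\Psi(U)\le\mathbb E\Psi(V)$ for all convex $\Psi$.

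**Theorem 1.** *Let $t\ge0$ and $r\ge1$.*

*(a) If $\omega$ is NBU, then $h_t(r)-h_t(0)\le_{cx}\rho S_r$ in (A1) and (A2).*

*(b) In (B1) and (B2), $h_t(r)-h_t(0)\ge_{cx}\rho S_r$.*

For exponential weights (a) is an equality, by Burke's theorem. System (A2) describes $t$ queues in series with Poisson arrivals. So (a) says that with NBU service times the departures are never more variable than the arrivals, however many queues there are.

Next we define a critical direction $\xi_c$.

* For SJ, put $\xi_c=q_0/(1-q_0)$, where $q_0=\mathbb P(\omega=\operatorname{ess\,inf}\omega)$. The shape is linear for $\xi\le\xi_c$ and not beyond [22, Section 3].
* For CG, let $\xi_c\ge1$ be the largest $\xi$ with $\gamma(\xi)=(1+\xi)\gamma(1)/2$. By symmetry, the directions we omit are exactly those of the face of the limit shape that contains the diagonal.

**Theorem 2.** *On $(\xi_c,\infty)$ the function $\gamma$ is $C^1$ and strictly concave, and $\kappa$ is locally doubling. That is, $\kappa[\xi-2\epsilon,\xi+2\epsilon]\le C\kappa[\xi-\epsilon,\xi+\epsilon]$ for small $\epsilon$, uniformly for $\xi$ in compact sets.*

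For $\xi>\xi_c$ and large $n$, put $L_n=L(0,(\lfloor n\xi\rfloor,n))$, and let $\sigma_n=\sigma_n(\xi)$ be the solution of
$$\kappa\big[\xi-\sigma_n^2/n,\ \xi+\sigma_n^2/n\big]=1/\sigma_n .$$
We write $\asymp$ for equality up to constant factors.

**Theorem 3.** *Let $q\ge1$. Uniformly for $\xi$ in compact subsets of $(\xi_c,\infty)$ and for large $n$,*
$$n\gamma(\xi)-\mathbb EL_n\ \asymp\ \|L_n-n\gamma(\xi)\|_q\ \asymp\ \sqrt{\operatorname{Var}L_n}\ \asymp\ \sigma_n .$$
*Moreover, for every $\lambda$ the probability $\mathbb P(L_n\le n\gamma(\xi)-\lambda\sigma_n)$ is bounded away from zero.*

**Corollary 4.** *In the range $\xi>\xi_c$ the following hold.*

*(a) $\operatorname{Var}L_n\asymp n^{2/3}$ whenever $\kappa[\xi-\epsilon,\xi+\epsilon]\asymp\epsilon$ as $\epsilon\to0$. The set of such $\xi$ is dense.*

*(b) $\operatorname{Var}L_n\ge c_\xi n^{2/3}$ for Lebesgue-almost every $\xi$, and $\operatorname{Var}L_n\le C_\xi n^{2/3}$ for $\kappa$-almost every $\xi$.*

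*(c) For every compact interval $K$ of positive length,*
$$\int_K(\operatorname{Var}L_n)^{3/2}\,\kappa(d\xi)\asymp n,\qquad \int_K(\operatorname{Var}L_n)^{-3/2}\,d\xi\asymp n^{-1}.$$

*(d) For every $\xi$ there is $c>0$ such that $n^c\le\operatorname{Var}L_n\le n^{1-c}$ for large $n$.*

**Corollary 5.** *In the generalized SJ model, suppose that $\omega=Ba$ is non-constant and satisfies (W), and that $b$ has all moments. Then Theorem 3 and Corollary 4 hold with $-L_n$ replaced by the generalized first-passage time.*

The region dominated by the vertical weights is covered by exchanging the coordinates.

These results fall short of the full conjecture in two ways. We do not identify the limit law. We also do not exclude that $\kappa$ is singular. By Theorem 3, the regularity of $\kappa$ is the only obstacle to the exponent $1/3$ in every direction $\xi>\xi_c$.

## 3. Proof of Theorem 1

Fix $t$ and $x<y$. Put $r=y-x$ and $N_r=h_t(r)-h_t(0)$. Let $\Psi$ be convex, with bounded continuous first and second derivatives. We prove that in case (a)
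$$\mathbb E\Psi(N_r)-\mathbb E\Psi(N_{r-1})\le\rho\,\mathbb E\Psi'(N_r),\tag{3.1}$$
and that the reverse inequality holds in case (b).

This suffices. Given $\Psi_0$ of the same kind, the function $\Psi(u)=\mathbb E\Psi_0(u+\rho S_1)$ satisfies $\Psi-\rho\Psi'=\Psi_0$. So (3.1) compares $N_r$ in the convex order with $N_{r-1}$ plus an independent copy of $\rho S_1$, and induction on $r$ finishes the proof.

The idea is to shift the profile by one site continuously, by sliding an extra site along it, and to integrate a differential form along this motion.

Divide the evolution into *stages*. In (A1) and (A2), a stage is one row. In (B1) and (B2), each step has two stages:

* a *noise stage*, which adds an i.i.d. sequence to the profile;
* a *filter stage*, which replaces $h(i)$ by $\max_{z\le i}h(z)$ or by $\max\{h(i-1),h(i)\}$.

After each stage, $h-h_0$ is a stationary sequence. It is integrable, by the condition on $\rho$ and the exponential moment. Hence $h(i)/i\to\rho$ as $|i|\to\infty$.

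Fix a stage. For a sequence $f$ of asymptotic slope $\rho$, let $X(f)$ and $Y(f)$ be the values at $x$ and $y$ at time $t$, when the later stages are run from $f$. These are piecewise affine in any finite set of entries and weights, and $X$ depends only on positions at most $x$. We integrate the form
$$\vartheta=\Psi'(Y-X)\,dX .$$

**Lemma 6.** *Let $s_1,s_2$ be the entries of a profile at positions $k,k+1$, or the weights at these positions in one row of (A1) or (A2). There is a bounded function $D\ge0$ such that every closed polygon $\Gamma$ in the $(s_1,s_2)$-plane satisfies $\int_\Gamma\vartheta=\iint n_\Gamma D$. Here $n_\Gamma$ is the clockwise winding number.*

*Proof.* Green's theorem gives the formula with
$$D=\Psi''(Y-X)\,(\partial_1X\,\partial_2Y-\partial_2X\,\partial_1Y).$$
Almost everywhere, $\partial_iX$ is the indicator that an optimal path for $X$ collects $s_i$, and likewise for $Y$.

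The left and right envelopes of two admissible paths are admissible, and together they collect the same weights. So the optimal path for $X$ can be taken weakly to the left of the one for $Y$. In the given row each path collects an interval of positions, and the two intervals are ordered. Therefore, if $X$ collects $s_2$ and $Y$ collects $s_1$, both paths collect both. This gives $D\ge0$. ∎

For a profile $h$, let $h^{k,\zeta}$ be the profile with $\zeta$ inserted at position $k$. It equals $h(i)$ for $i<k$, $\zeta$ for $i=k$, and $h(i-1)$ for $i>k$. With $h$ the actual profile after the given stage, define
$$J=\sum_{k=-K}^{x}\mathbb E\int_{\zeta=h(k-1)}^{h(k)}\vartheta\big(h^{k,\zeta}\big).$$

**The two ends.** After the last stage, $X$ and $Y$ are evaluations, and only $k=x$ contributes. Thus
$$J=\mathbb E\int_{h_t(x-1)}^{h_t(x)}\Psi'(h_t(y-1)-\zeta)\,d\zeta=\mathbb E\Psi(N_r)-\mathbb E\Psi(N_{r-1}).$$

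Before the first stage, $\partial_\zeta X$ is the indicator that the optimal path for $X$ starts at $k$. If $U,U'$ are independent exponentials of mean $\rho$, then
$$\mathbb E\int_0^Uf(v,U-v)\,dv=\rho\,\mathbb Ef(U,U').$$
So the $k$th term equals $\rho\,\mathbb E[\Psi'(h_t(y)-h_t(x));\ \text{the path starts at }k]$. Hence $J\to\rho\,\mathbb E\Psi'(N_r)$ as $K\to\infty$.

It remains to show that, up to $o(1)$ as $K\to\infty$, each stage decreases $J$ in case (a) and increases it in case (b).

The sums below telescope and leave one term at each end. The right-hand term moves only positions beyond $x$, so it vanishes. The left-hand term moves one entry or weight at position $-K$ by an integrable amount. Seen from $-K$, the law of the configuration does not depend on $K$. The probability that an optimal path for $X$ reaches back to $-K$ during this motion tends to zero. So this term is $o(1)$ by dominated convergence, and we omit it.

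Below, $h$ and $h'$ are the profiles before and after the stage, $\omega_i$ are the weights of the stage, and $\eta$ is an independent copy of one weight.

**A row of (A1) or (A2).** Let $O_k(\zeta,s_1,s_2)$ be the output of the row when the input is $h^{k,\zeta}$ and the weights are $\dots,\omega_{k-1},s_1,s_2,\omega_{k+1},\dots$, with $s_1$ at position $k$. Inserting $\eta$ does not change the law of the row. So the $k$th term of $J_{\rm before}$ is the expected integral along $O_k(\zeta,\eta,\omega_k)$, with $\zeta$ running from $h(k-1)$ to $h(k)$.

The $k$th term of $J_{\rm after}$ is the expected integral along two consecutive legs:
$$O_k(\zeta,0,\omega_k),\quad \zeta:h(k-1)\to h(k),\qquad\text{then}\qquad O_k(h(k),s,\omega_k-s),\quad s:0\to\omega_k .$$
To see this, put $e=h'(k-1)$. In (A2), the entry at $k$ is $\max(e,\zeta)$ on the first leg and $\max(e,h(k))+s$ on the second. In (A1), where $h$ is non-decreasing, it is $e$ and then $\min(e+s,h(k))$. In both cases it moves from $h'(k-1)$ to $h'(k)$, while the entry at $k+1$ stays equal to $h'(k)$. So the curve is $h'^{\,k,\cdot}$.

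Let $V_k^-$ and $V_k^+$ be the integrals along $O_k(\zeta,s,\omega_k)$, $s:0\to\eta$, with $\zeta=h(k-1)$ and $\zeta=h(k)$ respectively. The output $O_k(\zeta,s,\omega_k)$ depends on $(\zeta,s)$ only through its entry at $k$. Therefore $\vartheta$ integrates to zero around any rectangle in the $(\zeta,s)$-plane. This shows that the integral over $\zeta$ at $s=\eta$ exceeds the one at $s=0$ by $V_k^+-V_k^-$.

We also have $O_{k+1}(h(k),s,\omega_{k+1})=O_k(h(k),\omega_k,s)$. After shifting the index in $V^-$, we find that $J_{\rm before}-J_{\rm after}$ is the sum over $k$ of the expected integrals of $\vartheta$ over $O_k(h(k),s_1,s_2)$ along the polygon
$$(0,\omega_k)\to(\eta,\omega_k)\to(\omega_k,\eta)\to(\omega_k,0)\to(0,\omega_k).$$
We have added the second side to close the polygon. It has mean zero, because exchanging $\eta$ and $\omega_k$ reverses it.

The function $D$ of Lemma 6 does not depend on $(\eta,\omega_k)$. To find the expected winding number around a point $(a,b)$ with $a,b>0$, count crossings of the upward ray from that point. The first side contributes $\mathbf 1\{\eta>a,\ \omega_k>b\}$. The second has mean zero, the third is vertical, and the fourth contributes $-\mathbf 1\{\omega_k>a+b\}$. The expected winding number is therefore
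$$\mathbb P(\omega>a)\,\mathbb P(\omega>b)-\mathbb P(\omega>a+b)\ge0 .$$
So $J$ decreases, which proves (a).

**A noise stage.** Write $h'(i)=h(i)+\omega_i$; the sign of the noise plays no role. The $k$th term of $J_{\rm before}$ runs along $h'^{\,k,\zeta}$ from $\zeta=h(k-1)+\eta$ to $\zeta=h(k)+\eta$. The $k$th term of $J_{\rm after}$ runs along the same line from $h(k-1)+\omega_{k-1}$ to $h(k)+\omega_k$.

Write the entries at $k,k+1$ as $h(k)+s_1$ and $h(k)+s_2$. After shifting an index, $J_{\rm after}-J_{\rm before}$ is the sum over $k$ of the expected integrals along
$$(\eta,\omega_k)\to(\omega_k,\omega_k)\to(\omega_k,\eta).$$
Exchanging $\eta$ and $\omega_k$ gives the path $(\omega_k,\eta)\to(\eta,\eta)\to(\eta,\omega_k)$, which has the same expected integral. Together the two paths go clockwise around a square, whichever of $\eta,\omega_k$ is larger. By Lemma 6, $J$ increases.

**A filter stage.** Let $\zeta$ run from $h(k-1)$ to $h(k)$. In (B1), the filter maps $h^{k,\zeta}$ to $h'^{\,k,\zeta'}$ with $\zeta'=\max(h'(k-1),\zeta)$. This runs from $h'(k-1)$ to $h'(k)$, so $J$ is unchanged.

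In (B2), the image runs along $h'^{\,k,\cdot}$ from $h(k-1)$ to $h'(k)$, and then along $h'^{\,k+1,\cdot}$ from $h'(k)$ to $h(k)$. One of these two legs is trivial. Summing over $k$, the line $h'^{\,k,\cdot}$ is traversed from $h'(k-1)$ to $h(k-1)$ and then on to $h'(k)$. Again $J$ is unchanged. This proves (b). ∎

## 4. Proof of the upper bound in Theorem 3

From now on we replace $\omega$ by $\omega+M+1$, so that $\omega$ is NBU and $\omega\ge1$. This adds a linear function of $v-u$ to $L(u,v)$ and does not affect Theorems 2 and 3. Constants $c,C$ may depend on the weight law, on $q$, and on the compact sets fixed below.

Put $a=-\mathbb E\omega$ and $\mathcal R=(a,0)$ for SJ. Put $a=\mathbb E\omega$ and $\mathcal R=(a,\infty)$ for CG. We use the standard facts that $g$ is continuous, that $\mathbb EL(0,v)\le g(v)$, and that $\gamma(\xi)/\xi\to a$ as $\xi\to\infty$. Also $\gamma(\xi)-a\xi\to\infty$, because optimizing over two rows already gains order $\sqrt\xi$.

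Truncating the weights at $|v|^{1/4}$ and applying Azuma's inequality along antidiagonals gives, for every $\epsilon>0$,
$$\mathbb E\sup_{v\ge0}\big[L(-v,0)-g(v)-\epsilon|v|\big]<\infty.\tag{4.1}$$

For $\rho\in\mathcal R$, let $H(\rho)=\max_{\xi\ge0}[\gamma(\xi)-\rho\xi]$ and let $\xi(\rho)$ be a maximizer. Then
$$\ell_\rho(x,t)=\rho x+tH(\rho)\ge g(x,t).$$
The function $\xi(\rho)$ is non-increasing. It tends to $\infty$ at the lower end of $\mathcal R$ and to $0$ at the upper end.

Let $\mathcal L(u,v)$ be the passage time over paths whose first step is vertical, with value $-\infty$ if there are none. These times compose across rows. We have $\mathcal L\le L$, and $L(0,v)$ differs from $\mathcal L((0,-1),v)$ by at most $\omega_0$. By rotation, the process $z\mapsto\mathcal L((z,0),(x,t))$ has the same law as $z\mapsto\mathcal L(0,(x-z,t))$. Define
$$h^\rho(v)=\max_z\,[\rho S_z+\mathcal L((z,0),v)].$$
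This is system (A2), or the negative of system (A1). We have
$$\lim_{t\to\infty}\mathbb Eh^\rho(0,t)/t=H(\rho),\tag{4.2}$$
and the same holds with $S_z$ replaced by $z$. The lower bound comes from using a single starting point. The upper bound follows from (4.1) and the law of large numbers for $S$, because $\gamma(\xi)-\rho\xi$ decreases linearly for large $\xi$.

Fix a compact interval $K\subset(0,\infty)$ of directions. Choose $\rho_-<\rho_+$ with $\xi(\rho_+)<\min K$ and $\xi(\rho_-)>\max K$. Choose a compact interval $I\subset\mathcal R$ that contains both in its interior. All slopes below lie in $I$.

Let $\bar h(z)=h^\rho(z,t)-h^\rho(0,t)-\rho z$. Theorem 1(a) gives $\|\bar h(z)-\bar h(z')\|_q\le C|z-z'|^{1/2}$ for every $q$. Dyadic chaining then gives, uniformly in $t\ge0$, $r\ge1$ and bounded $\eta>0$,
$$\Big\|\max_{|z|\le r}|\bar h(z)|\Big\|_q\le C\sqrt r,\qquad \Big\|\sup_z\big(|\bar h(z)|-\eta|z|\big)\Big\|_q\le C/\eta.\tag{4.3}$$
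The second bound follows from the first by considering the ranges $|z|\le2^k\eta^{-2}$.

Now fix $v=(x,t)$ and write
$$A_\rho=h^\rho(v),\qquad \Lambda(\rho)=\ell_\rho(v),\qquad p(\rho)=x-t\xi(\rho).$$
Let $Z_\rho$ be the maximizing $z$ in the definition of $A_\rho$. Both $A_\rho$ and $\Lambda(\rho)$ are convex in $\rho$, with subgradients $S_{Z_\rho}$ and $p(\rho)$. In particular, $Z_\rho$ and $p(\rho)$ are non-decreasing.

**Proposition 7.** *If $[\rho-\delta,\rho+\delta]\subset I$ and $|p|\le\delta^{-2}$ on this interval, then*
$$\mathbb E e^{c\delta|A_\rho-\Lambda(\rho)|}\le C\qquad\text{and}\qquad \mathbb E e^{c\delta^2|S_{Z_\rho}|}\le C.$$

*Proof.* *Step 1: an inequality form of Rains' identity.* For slopes $\alpha<\beta$, put $\theta=1/\alpha-1/\beta$, which is comparable to $\beta-\alpha$. Define
$$A^\vee=\max(A_\alpha,A_\beta),\qquad A^\wedge=\max_z\,[\min(\alpha S_z,\beta S_z)+\mathcal L((z,0),v)].$$
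We claim that
$$\mathbb Ee^{\theta A^\wedge}\ \mathbb Ee^{-\theta A^\vee}\le1.\tag{4.4}$$

By Theorem 1(a),
$$\mathbb E\exp\theta[h^\alpha(x+R,t)-h^\alpha(x,t)]\le(1-\theta\alpha)^{-R}.$$
Tilt the measure by $(1-\theta\alpha)^Re^{\theta\alpha S_R}$. This changes the initial slope on $(0,R]$ from $\alpha$ to $\beta$. Under the tilted law,
$$\mathbb E\Big[e^{\theta(h(x+R,t)-h(R,0))}\,e^{-\theta h(x,t)}\Big]\le1 .$$
As $R\to\infty$, the first factor depends only on columns beyond $R/2$ with probability tending to one. So the two exponents converge in law to independent copies of $\theta A^\wedge$ and $-\theta A^\vee$. Fatou's lemma gives (4.4).

*Step 2: an estimate at one scale.* Let $[\rho'-\delta',\rho'+\delta']\subset I$ be arbitrary, and put
$$W=\frac1{\delta'}\,\mathbb E\max_\pm(A_{\rho'\pm\delta'}-A_{\rho'}),\qquad \eta=(W+\delta'^{-2})^{-1/2}\le\delta'.$$
Convexity gives $\mathbb E|S_{Z_{\rho'}}|\le W$ and $\mathbb E\max_\pm(A_{\rho'\pm\eta}-A_{\rho'})\le\eta W\le1/\eta$. We show that
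$$\mathbb Ee^{c\eta(A_{\rho'}-\mathbb EA_{\rho'})}\le C,\qquad|\mathbb EA_{\rho'}-\Lambda(\rho')|\le C/\eta.\tag{4.5}$$

Splitting according to the sign of $z$ shows that $A_{\rho'}$ is at most the larger of the variables $A^\wedge$ for the pairs $(\rho',\rho'+\eta)$ and $(\rho'-\eta,\rho')$. For both pairs, $\mathbb EA^\vee\le\mathbb EA_{\rho'}+1/\eta$. By (4.4) and Jensen's inequality, $\mathbb Ee^{\theta A^\wedge}\le e^{\theta\mathbb EA^\vee}$. This proves the first bound.

The sequence $\mathbb E\max_z[\rho'z+\mathcal L((z,0),(0,t))]$ is superadditive in $t$. By (4.2) it is at most $tH(\rho')$. Writing $Z=Z_{\rho'}$ and applying (4.3) to $S$, we get
$$\mathbb EA_{\rho'}\le\Lambda(\rho')+C\,\mathbb E|S_Z-Z|\le\Lambda(\rho')+C(\eta W+1/\eta).$$

In the other direction, decompose at row $jt$ and use (4.3):
$$\mathbb Eh^{\rho'}(x,(j+1)t)-\mathbb Eh^{\rho'}(0,jt)\le C/\eta+\mathbb E\max_z\,[\rho'z+\eta|z|+\mathcal L((z,0),v)].$$
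By Jensen's inequality over $S$, the last expectation is at most $\mathbb E\max_\pm A_{\rho'\pm\eta}\le\mathbb EA_{\rho'}+1/\eta$. By (4.2), the Cesàro limit in $j$ of the left side is $\Lambda(\rho')$. This completes the proof of (4.5).

*Step 3: iteration.* Let $U(\rho')=\mathbb E|A_{\rho'}-\Lambda(\rho')|$. By (4.5), $U(\rho')\le C(1/\delta'+\sqrt W)$. If $[\rho'-\delta',\rho'+\delta']\subset[\rho-\delta,\rho+\delta]$, then
$$W\le\delta^{-2}+\big(U(\rho'-\delta')+U(\rho')+U(\rho'+\delta')\big)/\delta'.$$
Let $U_j$ be the supremum of $U$ over $|\rho'-\rho|\le(1-2^{-j-1})\delta$. Taking $\delta'=2^{-j-2}\delta$ gives
$$U_j\le C\Big(2^j/\delta+\sqrt{2^jU_{j+1}/\delta}\Big)\le U_{j+1}/4+C2^j/\delta .$$
The sequence $U_j$ is bounded, so $U_0\le C/\delta$.

For $|\rho'-\rho|\le\delta/4$ and $\delta'=\delta/4$, it follows that $W\le C\delta^{-2}$. Then (4.5) gives $\mathbb Ee^{c\delta(A_{\rho'}-\Lambda(\rho))}\le C$ for these $\rho'$.

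*Step 4: the lower tail.* Take $\alpha=\rho+\delta/16$ and $\beta=\rho+\delta/8$. Then
$$\mathbb EA^\wedge\ge\mathbb EA_\alpha-(\beta-\alpha)\mathbb E|S_{Z_\alpha}|\ge\Lambda(\rho)-C/\delta.$$
So (4.4) gives $\mathbb Ee^{-\theta(A^\vee-\Lambda(\rho))}\le C$.

By convexity, each of $A_\alpha,A_\beta$ is at most a convex combination of $A_\rho$ and $A_{\rho+\delta/4}$ with weight at least $1/2$ on $A_\rho$. Together with Step 3, this bounds the lower tail of $A_\rho$. The bound on $S_{Z_\rho}$ follows from $\delta|S_{Z_\rho}|/4\le\max_\pm(A_{\rho\pm\delta/4}-A_\rho)$. ∎

**Lemma 8.** *If $[\rho,\rho+\delta]\subset I$ and $p(\rho)\ge P>0$, then $\mathbb P(Z_{\rho+\delta}\le0)\le Ce^{-c\delta\sqrt P}$. The symmetric statement holds when $p(\rho)\le-P$.*

*Proof.* We may assume $\delta\sqrt P\ge3$. Put $\delta_k=2^{-k-1}\delta$, $\rho_0=\rho$ and $\rho_{k+1}=\rho_k+\delta_k$. Since $p$ is bounded, there is a first $k$ with $p(\rho_{k+1})\le4p(\rho_k)$. Then $P'=p(\rho_k)\ge4^kP$, so $\delta_k\sqrt{P'}\ge\delta\sqrt P/2$.

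Proposition 7 applies at $\alpha=\rho_k+\delta_k/3$ and at $\beta=\rho_k+2\delta_k/3$, with radius $1/(2\sqrt{P'})$. Also $\Lambda(\beta)-\Lambda(\alpha)\ge\delta_kP'/3$. If $Z_{\rho+\delta}\le0$, then $Z_\beta\le0$, and hence $A_\beta\le A_\alpha$. This has probability at most $Ce^{-c\delta_k\sqrt{P'}}$. ∎

**Lemma 9.** *Let $x/t\in K$, $\beta\in[\rho_-,\rho_+]$, $P>0$ and $r\ge1$. If $p(\beta)\ge P$ or $P\le1$, then*
$$\Big\|\max_{0\le y\le r}\big[\mathcal L(0,(x+y,t))-\mathcal L(0,v)-\beta y\big]\Big\|_q\le C\big(\sqrt r+r/\sqrt P\big).$$
*The same holds for $-r\le y\le0$ if $p(\beta)\le-P$ or $P\le1$.*

*Proof.* If $Z_{\beta'}\ge0$, a path-crossing argument gives, for $y\ge0$,
$$\mathcal L(0,(x+y,t))-\mathcal L(0,v)\le h^{\beta'}(x+y,t)-h^{\beta'}(v).$$
Try in turn the slopes $\beta_j=\min(\beta+2^j/\sqrt P,\max I)$, $j\ge0$, and stop at the first one with $Z_{\beta_j}\ge0$.

As long as $\beta_j<\max I$, the $j$th attempt fails with probability at most $Ce^{-c2^j}$. This follows from Lemma 8, and it is trivial when $P\le1$, since then $2^j\le C$. If we stop at $j$, then by (4.3) the maximum is bounded by a variable whose $L^{2q}$ norm is at most $C\sqrt r+2^jr/\sqrt P$. Hölder's inequality and summation over $j$ give the required bound on the event that some attempt succeeds.

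Since $p(\rho_+)\ge ct$, Lemma 8 shows that the attempt at $\max I$ fails with probability at most $Ce^{-c\sqrt t}$. On that event we bound the maximum by $Cr$ plus the sum of all weights in the rectangle, which has $L^{2q}$ norm at most $Ct(t+r)$. The resulting contribution is at most $C(1+r/\sqrt t)$. This suffices because $P\le Ct$. The case $y\le0$ is symmetric. ∎

With $|\cdot|$ denoting the length of an interval, define
$$w(v)=\inf\big\{w\ge1:\ |\{\rho\in I:|p(\rho)|\le w\}|\ge w^{-1/2}\big\}.$$

**Proposition 10.** *If $x/t\in K$, then $\|\mathcal L(0,v)-g(v)\|_q\le C\sqrt{w(v)}$.*

*Proof.* Put $w=w(v)$ and $\delta=w^{-1/2}$. Note that $w\le Ct$. Let $\rho_0$ be a slope with $\Lambda(\rho_0)=g(v)$. The interval $\{|p|\le2w\}$ has length at least $\delta/\sqrt2$, and its closure contains $\rho_0$. So there is $\rho_1$ within $\delta$ of $\rho_0$ at which Proposition 7 applies with radius $\delta/4$, and $|\Lambda(\rho_1)-g(v)|\le2\sqrt w$.

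Write $Z=Z_{\rho_1}$. Proposition 7 and (4.3) give, for every $q$,
$$\|A_{\rho_1}-g(v)\|_q\le C\sqrt w,\qquad\|Z\|_q\le Cw,\qquad\|S_Z-Z\|_q\le C\sqrt w.$$
Moreover,
$$0\le A_{\rho_1}-\mathcal L(0,v)=\rho_1(S_Z-Z)+\big[\mathcal L((Z,0),v)-\mathcal L(0,v)+\rho_1Z\big].$$
It remains to bound the bracket from above.

Put $\beta_+=\min(\rho_0+2\delta,\rho_+)$ and $\beta_-=\max(\rho_0-2\delta,\rho_-)$. If $w>2$, the definition of $w(v)$ and the bounds $\pm p(\rho_\pm)\ge ct$ give $\pm p(\beta_\pm)\ge cw$. So Lemma 9 applies at $\beta_\pm$ with $P\asymp w$. For $w\le2$ it applies with $P=1$.

By the rotation symmetry, the maximum over $|z|\le2^kw$ of $\mathcal L((z,0),v)-\mathcal L(0,v)+\rho_1z$ therefore has $L^{2q}$ norm at most $C2^k\sqrt w$. The probability that $|Z|>2^{k-1}w$ decays faster than any power of $2^{-k}$. Hölder's inequality and summation over $k$ finish the proof. ∎

## 5. Proof of Theorem 2

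Let $d=(0,1)$ for SJ and $d=(-1,1)$ for CG. Put
$$\mathcal G=\{\rho\in\mathcal R:\ell_\rho(d)>0\}=(a,\rho_c).$$
Here $\rho_c=-\operatorname{ess\,inf}\omega$ for SJ and $\rho_c=\gamma(1)/2$ for CG. In both cases $\xi_c$ is the largest maximizer at $\rho_c$, so $\xi(\rho)\to\xi_c$ as $\rho\uparrow\rho_c$. We will show that the measure $\mu=H''=-d\xi(\rho)$ is locally doubling on $\mathcal G$.

Fix a compact interval $I_0\subset\mathcal G$ and a compact neighbourhood $I_1\subset\mathcal G$ of it. Choose $K$ to contain a neighbourhood of all maximizers for slopes in $I_1$. Let $\rho\in I_0$ and let $\delta$ be small. We write
$$\mu(\delta)=\mu[\rho-\delta,\rho+\delta],\qquad \sigma=1/\delta,\qquad w=\delta^{-2},$$
$$\langle u\rangle=u_1-\xi(\rho)u_2,\qquad T(u,v)=\mathcal L(u,v)-\ell_\rho(v-u),\qquad m(v)=\mathbb EL(0,v)-\ell_\rho(v)\le0.$$
The maximizers for slopes in $[\rho-\delta,\rho+\delta]$ fill an interval of length $\mu(\delta)$ that contains $\xi(\rho)$.

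We will use Proposition 10 in the following form. Let $y$ lie in row $s$ and have its direction $y_1/s$ in $K$. Suppose that $|\langle y\rangle|\le Dw$ and $s\mu(\delta)\le Dw$, where $D\ge1$. Then $w(y)\le2Dw$, so
$$\|\mathcal L(0,y)-g(y)\|_q\le C\sqrt D\,\sigma.\tag{5.1}$$
Suppose also that $y_1/s$ is a maximizer for a slope within $2\delta$ of $\rho$. Then convexity gives $\ell_\rho(y)-g(y)\le2\delta|\langle y\rangle|$, and so
$$\mathbb ET(0,y)\ge-CD\sigma.\tag{5.2}$$

The next lemma is the only place where Theorem 1(b) is used.

**Lemma 11.** *For every $D$ there are $c,R_0>0$ with the following property. If $v$ and $v'=v+Rd$ lie in the open quadrant, $|R|\ge R_0$ and $m(v')\ge-D\sqrt{|R|}$, then $m(v)\le-c\sqrt{|R|}$.*

*Proof.* Put $\rho_B=\ell_\rho(d)>0$ and
$$\hat h(u)=\max_z\,[\rho_BS_z+L(zd,u)]-\ell_\rho(u).$$
Up to the linear term, this is (B1) or (B2), read along lines parallel to $d$. The mean of $\hat h$ is constant on each such line. Let $e_j=\mathbb E\hat h(jv)$. The argument for (4.2) gives $\limsup_j e_j/j\le0$.

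For $u=(j+1)v$, consider paths through $u-v$ and paths through $u-v'$. Applying Jensen's inequality to the last portion of these paths gives
$$e_{j+1}\ge e_j+m(v)+\mathbb E\big(\hat h(u-v')-\hat h(u-v)+m(v')-m(v)\big)^+.$$
By Theorem 1(b) and $m(v)\le0$, the last term is at least
$$\mathbb E\big(\pm\rho_B(S_{|R|}-|R|)-D\sqrt{|R|}\big)^+ ,$$
with the sign determined by $R$. By the central limit theorem this is at least $c\sqrt{|R|}$ for large $|R|$. Average over $j$. ∎

**Lemma 12.** *Consider two rows at distance $s$, where $s\mu(\delta)\le w$. For $\epsilon>0$, define*
$$R_\epsilon=\sup_{u,v}\Big[T(u,v)+\tfrac\delta2|\langle v-u\rangle|-\epsilon\delta\big(|\langle u\rangle|+|\langle v\rangle|\big)\Big],$$
*with $u$ in the lower row and $v$ in the upper row. Then $\mathbb ER_\epsilon^+\le C_\epsilon\sigma$.*

*Proof.* Let $\beta=\rho\pm\delta/2$. Start the profile $h^\beta$ from the lower row, and put $\tilde h=h^\beta-\ell_\beta$. Then $\mathcal L(u,v)\le h^\beta(v)-h^\beta(u)$, and
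$$(\ell_\beta-\ell_\rho)(v-u)\le(\beta-\rho)\langle v-u\rangle+s\delta\mu(\delta)/2.$$
Hence
$$T(u,v)\le\tilde h(v)-\tilde h(u)+(\beta-\rho)\langle v-u\rangle+\sigma.$$

Let $u_0,v_0$ be the points of the two rows that are nearest to the line $\langle\cdot\rangle=0$. Proposition 7 gives $\mathbb E|\tilde h(v_0)-\tilde h(u_0)|\le C\sigma$. Apply (4.3) in each row with $\eta=\epsilon\delta$, and choose the sign of $\beta-\rho$ opposite to that of $\langle v-u\rangle$. ∎

The next two lemmas concern times $t$ that satisfy
$$t\mu(\delta)\le w\le t\mu(2\delta),\qquad t\ge C_0w.\tag{5.3}$$

**Lemma 13.** *Let $D\ge1$. If $C_0$ is large and $\delta$ is small, depending on $D$, then (5.3) implies the following. Every $v$ in a row between $t$ and $2t$ with $|\langle v\rangle|\le Dw$ satisfies $m(v)\le-c\sigma$ and $\operatorname{Var}T(0,v)\le C\sigma^2$. The constants $c,C$ depend on $D$.*

*Proof.* The variance bound is (5.1).

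The maximizers for slopes within $2\delta$ of $\rho$ fill an interval of length at least $w/t$. So they include an interval of length $w/(2t)$ on one side of $\xi(\rho)$, say the right side. By (5.2), every $v'$ in a row between $t/2$ and $3t$ with $0\le\langle v'\rangle\le w/4$ has $m(v')\ge-C\sigma$.

The quantity $|\langle d\rangle|$ is bounded above and below. Hence at least $cw$ consecutive integers $R$ give $0\le\langle v+Rd\rangle\le w/4$. All of them satisfy $|R|\le CDw\le t/2$. Choose one with $|R|\ge cw/3$ and apply Lemma 11. ∎

**Lemma 14.** *There are constants $C_0,c_1,\delta_0>0$ and, for each $k\ge1$, a constant $p_k>0$, with the following property. If $\delta\le\delta_0$ and (5.3) holds, then for every $s$, with probability at least $p_k$,*
$$T(u,v)\le-c_1k\sigma+\tfrac\delta4|\langle u\rangle|\qquad\text{for all $u$ in row $s$ and $v$ in row $s+kt$.}\tag{5.4}$$

*Proof.* All the events below are monotone in the weights in the same direction. By Harris' inequality, the probability of an intersection is at least the product of the probabilities. In Steps 1 and 2 the points $u,v$ lie in two rows at distance $t$, which we call rows $0$ and $t$, and we write $\Delta=|\langle v-u\rangle|$. A *box* is an interval in a row with at most $\eta w/3$ points, where $\eta\le1/4$ is chosen below.

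*Step 1: one starting box.* Let $U$ be a box in row $0$. We claim that with probability at least $c$,
$$T(u,v)\le-c_1(\sigma+\delta\Delta)\qquad\text{for all }u\in U\text{ and all }v.\tag{5.5}$$

By translation we may assume $|\langle u\rangle|\le w$ on $U$. Lemma 12 with $\epsilon=1/8$ gives a constant $K_0$, independent of $C_0$ and $\eta$, with the following property. With probability at least $1/2$, we have $T(u,v)\le-\sigma-\delta\Delta/4$ whenever $u\in U$ and $\Delta\ge K_0w$.

Apply Lemma 13 with $D=K_0+3$. This fixes $C_0$ and a constant $c_2$ such that $m(v)\le-c_2\sigma$ for the points considered there.

The points $v$ with $\Delta\le K_0w$ for some $u\in U$ are covered by a bounded number of boxes $V$. Fix one of them. Put $\delta'=\delta/\sqrt\eta\ge2\delta$ and $s'=\lfloor\eta w/\mu(\delta')\rfloor$. By (5.3), $s'\le\eta t$. For small $\delta$ we also have $s'\mu(\delta')\ge\eta w/2$.

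Apply (5.2) with $\delta'$ in place of $\delta$. It shows that row $s'$ contains an interval $Q$ of at least $\eta w/3$ points $y$ with
$$|\langle y\rangle|\le\eta w,\qquad \mathbb ET(0,y)\ge-C\sqrt\eta\,\sigma,$$
where $C$ does not depend on $\eta$. Choose $u^-$ in row $-s'$ and $v^+$ in row $t+s'$ such that $U-u^-\subset Q$ and $v^+-V\subset Q$.

The pair that maximizes $T$ on $U\times V$ depends only on rows $1,\dots,t$. Joining it to $u^-$ and $v^+$ gives
$$\max_{U\times V}T\le\mathbb E\big[T(u^-,v^+)\mid\text{rows }1,\dots,t\big]+2C\sqrt\eta\,\sigma .$$
Choose $\eta$ so that $2C\sqrt\eta\le c_2/3$. By Lemma 13, the conditional expectation has mean at most $-c_2\sigma$ and variance at most $C\sigma^2$. Cantelli's inequality then gives $\mathbb P(\max_{U\times V}T\le-c_2\sigma/3)\ge c$.

Intersecting these events with the one for $\Delta\ge K_0w$ proves (5.5), with $c_1=\min\{1/4,\ c_2/(3K_0+3)\}$.

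*Step 2: all starting points.* Put $\epsilon=c_1/(3k)$. With probability at least $1/2$ we have $R_\epsilon\le2C_\epsilon\sigma$. On that event,
$$T(u,v)\le-c_1(\sigma+\delta\Delta)+3\epsilon\delta|\langle u\rangle|\tag{5.6}$$
for all $v$ and all $u$ with $|\langle u\rangle|\ge(2C_\epsilon+1)w/\epsilon$. The remaining $u$ are covered by a number of boxes that depends only on $k$. By Step 1, the bound (5.6) holds for all $u,v$ with probability at least $c(k)>0$.

*Step 3: concatenation.* Suppose that (5.6) holds in $k$ consecutive slabs of height $t$. Let a path from $u$ have displacements $\Delta_1,\dots,\Delta_k$ in these slabs. Each intermediate point $y$ satisfies $|\langle y\rangle|\le|\langle u\rangle|+\sum_j\Delta_j$. Summing (5.6) and using $3k\epsilon=c_1\le1/4$ gives (5.4). ∎

**Proof of Theorem 2.** We show that $\mu(2\delta)\le C\mu(\delta)$ for $\rho\in I_0$ and $\delta\le\delta_0$. We may assume $\mu(2\delta)>0$. Put
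$$t=\big\lceil w\,(C_0+1/\mu(2\delta))\big\rceil,$$
so that $w\le t\mu(2\delta)\le Cw$. Let $k$ be a large constant and let $N=\lceil1/p_k\rceil$. It suffices to rule out
$$kNt\,\mu(\delta)\le w.\tag{5.7}$$

Suppose that (5.7) holds. Then (5.3) holds as well. Let $v^*$ be the point of row $kNt$ nearest to the line $\langle\cdot\rangle=0$, and put $X=T(0,v^*)$. By (5.1) and the Lipschitz continuity of $g$, we have $\mathbb E|X|\le C\sigma$.

For $1\le j\le N$, let $\mathcal B_j$ be the event (5.4) for rows $(j-1)kt$ and $jkt$. These events are independent. On $\mathcal B_j$ we have $X\le Y_j-c_1k\sigma$, where
$$Y_j=\max_u\big[T(0,u)+\tfrac\delta4|\langle u\rangle|\big]+\max_vT(v,v^*)$$
and $u,v$ range over those two rows. The variable $Y_j$ is independent of $\mathcal B_j$, and Lemma 12 gives $\mathbb EY_j^+\le C\sigma$. The constants in the bounds for $X$ and $Y_j$ do not depend on $k$ or $N$.

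Choose $N'\le N$ with $1\le\sum_{j\le N'}\mathbb P(\mathcal B_j)\le2$. Then
$$(1-e^{-1})\,c_1k\sigma\le c_1k\sigma\,\mathbb P\Big(\bigcup_{j\le N'}\mathcal B_j\Big)\le\mathbb E|X|+\sum_{j\le N'}\mathbb P(\mathcal B_j)\,\mathbb EY_j^+\le3C\sigma .$$
This is false for large $k$. Hence $\mu$ is locally doubling on $\mathcal G$.

The measure $\mu$ is non-zero, since $\xi(\rho)\to\infty$ as $\rho\downarrow a$. A non-zero locally doubling measure on an interval has full support and no atoms. So $\rho\mapsto\xi(\rho)$ is a decreasing homeomorphism from $\mathcal G$ onto $(\xi_c,\infty)$, and its inverse is $\gamma'$. This gives differentiability and strict concavity.

Finally, the doubling property of $\mu$ says that this homeomorphism is locally quasisymmetric. The inverse of a quasisymmetric map is quasisymmetric, so $\kappa$ is locally doubling. ∎

## 6. Proof of Theorem 3 and its corollaries

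**Proof of Theorem 3.** Let $\rho=\gamma'(\xi)$, and let $\delta_t$ solve $t\mu(\delta)=\delta^{-2}$. Since $\mu$ has full support and no atoms, $\delta_t\to0$, and (5.3) holds for $\delta=\delta_t$ and all large $t$. Both statements are uniform for $\xi$ in compact sets.

The interval $[\gamma'(\xi+\sigma_n^2/n),\gamma'(\xi-\sigma_n^2/n)]$ contains $\rho$, has length $1/\sigma_n$, and has $\mu$-measure $2\sigma_n^2/n$. By doubling, $\mu(1/\sigma_n)\asymp\sigma_n^2/n$. The function $\delta^2\mu(\delta)$ grows at least quadratically in $\delta$. It follows that
$$\delta_n\asymp1/\sigma_n,\qquad\text{and}\qquad \delta_t\le\delta_n\sqrt{n/t}\quad\text{for }t\le n.$$

Let $v=(\lfloor n\xi\rfloor,n+1)$. Up to a term bounded in $L^q$, the variable $L_n-n\gamma(\xi)$ has the law of $T(0,v)$. So (5.1) gives $\|L_n-n\gamma(\xi)\|_q\le C\sigma_n$. Lemma 13 gives $n\gamma(\xi)-\mathbb EL_n\ge c\sigma_n$.

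For the last assertion, fix $k$ and apply Lemma 14 with $t=\lfloor n/k\rfloor$ and $\delta=\delta_t$. With probability at least $p_k$, every $u$ in row $kt$ satisfies
$$T(0,u)\le-c_1k/\delta_t\le-c\sqrt k\,\sigma_n.$$
By Lemma 12 with $\delta=\delta_n$, the remaining rows independently add at most $C\sigma_n$ with probability at least $1/2$. Taking $k$ large shows that $\mathbb P(L_n\le n\gamma(\xi)-\lambda\sigma_n)\ge c(\lambda)>0$ for every $\lambda$.

Markov's inequality gives $\mathbb P(L_n\ge n\gamma(\xi)-C\sigma_n)\ge1/2$. Taking $\lambda=C+1$ yields $\operatorname{Var}L_n\ge c\sigma_n^2$. ∎

**Proof of Corollary 4.** By the definition of $\sigma_n$, a bound $\kappa[\xi-\epsilon,\xi+\epsilon]\le C\epsilon$ gives $\sigma_n\ge cn^{1/3}$. The reverse bound gives $\sigma_n\le Cn^{1/3}$. By differentiation of measures, the first bound holds Lebesgue-almost everywhere and the second holds $\kappa$-almost everywhere. This proves (b) and the first claim of (a).

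For density, start from any short interval, and let $\lambda$ be its ratio of $\kappa$-measure to length. Bisect repeatedly. Keep the half with the smaller ratio if the current ratio is at least $\lambda$, and the other half otherwise. By doubling, each step changes the ratio by a bounded factor, so it stays comparable to $\lambda$. Doubling then gives $\kappa[\xi-\epsilon,\xi+\epsilon]\asymp\epsilon$ at the limit point $\xi$.

For (c), cover $K$ by consecutive intervals $J$ with $n|J|\,\kappa(J)^2=1$. By doubling, $\sigma_n\asymp1/\kappa(J)$ on $J$. Hence
$$\int_J\sigma_n^3\,d\kappa\asymp n|J|,\qquad\int_J\sigma_n^{-3}\,d\xi\asymp\kappa(J)/n.$$
Sum over $J$.

Part (d) holds because a doubling measure satisfies $\epsilon^{C}\le\kappa[\xi-\epsilon,\xi+\epsilon]\le\epsilon^{c}$ for small $\epsilon$. ∎

**Proof of Corollary 5.** Let $\hat F$ be the generalized passage time from the origin. Let $F$ be the SJ passage time from the origin with weights $Ba$, and put $x=\lfloor n\xi\rfloor$. Ransford [22, Section 3] proved that
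$$F(x,n)\le\hat F(x,n)\le F(x,n)+\sum_{j=1}^{\mathcal D}b_{0,j}.$$
Here $\mathcal D$ is independent of $b$ and has the same law as
$$\mathcal E=\max\{k:F(x,n-k)=F(x,n)\}.$$

Let $\rho=\gamma'(\xi)$, so that $H(\rho)=\ell_\rho(d)>0$. Then $g(x,n-k)\le g(x,n)-kH(\rho)+C$. For $k\le cn$, the definition of $w(\cdot)$ gives $w(x,n-k)\le C(\sigma_n^2+k)$. Proposition 10 therefore yields, for every $q$,
$$\mathbb P(\mathcal E\ge k)\le C_q\big((\sigma_n+\sqrt k)/k\big)^q\qquad\text{for }k\le cn.$$
Since $\mathcal E\le n$, it follows that $\|\mathcal E\|_q\le C\sigma_n$. Thus $\|\hat F-F\|_q\le C\sigma_n$, which gives the upper bounds.

The lower bounds on the mean and on the tail probability pass from $F$ to $\hat F$ because $\hat F\ge F$. The variance lower bound then follows as in the proof of Theorem 3. ∎
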